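\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\A}{\mathbb A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\calF}{\mathcal F}
\newcommand{\calO}{\mathcal O}
\newcommand{\ovX}{\overline X}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}

\title{Contractible surfaces in motivic homotopy theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the affine plane is the only smooth $\A^1$-contractible surface over an arbitrary field. This was previously known in characteristic zero. We also show that every $\A^1$-connected form of the affine plane is trivial, and we construct non-trivial forms that are finite images of the plane. The proof extracts separable families of affine lines from $\A^1$-connectedness and uses their degree functions to descend coordinates along purely inseparable extensions.

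As an application, every retract of a polynomial ring in three variables over a field is a polynomial ring. This settles the remaining case of Costa's question in positive characteristic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Characterizations of the affine plane}
Criteria for recognizing the affine plane underlie much of affine algebraic geometry. Ramanujam \cite{Ra} proved that a smooth complex surface that is contractible and simply connected at infinity is isomorphic to $\A^2$, and that contractibility alone does not suffice. Fujita \cite{Fu1} and Miyanishi--Sugie \cite{MS} characterized $\A^2$ among smooth affine surfaces over an algebraically closed field $k$ of characteristic zero by the conditions
\begin{equation}\label{eq:criterion}
\Pic(X)=0,\qquad \calO(X)^\times=k^\times,\qquad \overline\kappa(X)=-\infty .
\end{equation}
Here $\overline\kappa$ is the logarithmic Kodaira dimension. Russell \cite{Ru2} removed the assumption on the characteristic. Since separable forms of $\A^2$ are trivial by Kambayashi's theorem \cite{Ka}, this gives a criterion over every perfect field.

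Over an imperfect field, already the affine line has non-trivial purely inseparable forms \cite{Ru1}. Thus no condition on $X_{\bar k}$ characterizes the plane, and results over such fields require separate arguments. For instance, the cancellation theorem for $\A^2$ was extended to imperfect fields by Bhatwadekar and Gupta \cite{BG}.

\subsection{Contractible surfaces}
A smooth $k$-scheme $X$ is \emph{$\A^1$-contractible} if $X\to\Spec k$ is an isomorphism in the homotopy category $\mathbf H(k)$ of Morel and Voevodsky \cite{MV}. Asok and Doran \cite{AD} found such schemes in dimensions at least four that are not affine spaces. In dimension three, examples include the Koras--Russell threefolds of the first kind \cite{DF} and, in positive characteristic, the threefolds of Asanuma \cite{As,Gu}. This leaves the question whether $\A^2$ is the only smooth $\A^1$-contractible surface. We refer to \cite{AO} for a survey, and to \cite{Ma} for the question over a base scheme.

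Choudhury and Roy \cite{CR} gave a positive answer in characteristic zero. They show that an $\A^1$-connected surface is dominated by a family of affine lines, and deduce \eqref{eq:criterion}. In positive characteristic there are two obstacles. An inseparable family of affine lines does not force $\overline\kappa=-\infty$, and an isomorphism with $\A^2$ over $\bar k$ need not descend to $k$. We remove both.

\begin{theorem}[Theorem \ref{th:contractible}]\label{th:A}
Over any field $k$, every $\A^1$-contractible smooth surface is isomorphic to $\A^2_k$.
\end{theorem}

We deduce this from the following criterion.

\begin{theorem}[Theorem \ref{th:criterion}]\label{th:B}
Let $X$ be a connected smooth affine surface over a field $k$ with $\Pic(X_{\bar k})=0$. Suppose there is a separable dominant morphism $Y\to X$, where $Y$ is smooth and $\A^1$-connected. Then $X\cong\A^2_k$. In particular, every $\A^1$-connected form of $\A^2_k$ is trivial.
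\end{theorem}

Separability cannot be omitted, even when $X$ is a form of the plane; see Section \ref{sect:example}.

\subsection{Retracts, fibrations, and descent}

\subsubsection{Retracts of polynomial rings}
Costa \cite{Co} asked whether every retract of $k[x_1,\dots,x_n]$ is a polynomial ring over $k$, and proved this for $n\le2$. Nagamine \cite{Na} settled the case $n=3$ in characteristic zero. In positive characteristic, Gupta's counterexample to cancellation \cite{Gu} gives a negative answer for $n\ge4$, while for $n=3$ there are partial results in \cite{KNS}.

\begin{theorem}[Theorem \ref{th:retracts}]
Over any field $k$, every two-dimensional retract of a polynomial ring $k[x_1,\dots,x_n]$ is a polynomial ring. Consequently, Costa's question has a positive answer for $n=3$.
\end{theorem}

\subsubsection{Fibrations}
Theorem \ref{th:A} also shows that all fibers of an $\A^1$-contractible smooth scheme of relative dimension two are affine planes; see Corollary \ref{cor:fibers}. Imperfect fields are unavoidable here, since they occur as residue fields of the base.

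\subsubsection{Degree functions}
The proofs have two new ingredients. First, we collapse all inseparable morphisms to $X$ to a single point. The result is a Nisnevich sheaf, and its failure to be $\A^1$-invariant produces a separable family of affine lines on $X$ (Proposition \ref{prop:family}).

Second, such a family defines a degree function on $\calO(X)$ over the given field. When $X$ becomes a plane after an inseparable extension of degree $p$, we show that the descent datum preserves a weighted degree in suitable coordinates (Proposition \ref{prop:weighted}). This uses a version of the Shestakov--Umirbaev inequality \cite{SU} that is valid in all characteristics, with additional arguments in characteristics $2$ and $3$. Over $\mathbb C$, degree functions with the positivity properties used here were studied by Favre and Jonsson \cite{FJ}.

\subsection{Notation}
Throughout, $k$ is a field with algebraic closure $\bar k$. A morphism of connected smooth $k$-schemes is \emph{separable} if it is smooth at the generic point of the source. Equivalently, it is dominant and induces a separable extension of function fields. The degree of zero is $-\infty$.
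\begin{center}
\begin{tabular}{l|l}
$\Sm_k$ & smooth separated $k$-schemes of finite type\\
$\mathbf H(S)$ & unstable $\A^1$-homotopy category of a scheme $S$\\
$\deg$ & degree in $t$ of a function or differential form\\
$\deg_0$, $g^+$ & weighted degree, leading form of $g$\\
$g_x$, $g_y$ & partial derivatives of a polynomial $g$
\end{tabular}
\end{center}

\section{Separable families of affine lines}\label{sect:families}

In this section we turn $\A^1$-connectedness into a statement about coordinate rings. A presheaf $\calF$ on $\Sm_k$ is $\A^1$-invariant if $\calF(U)\to\calF(U\times\A^1)$ is bijective for all $U$.

\begin{definition}
A scheme $Y\in\Sm_k$ is \emph{weakly $\A^1$-connected} if $\calF(\Spec k)\to\calF(Y)$ is bijective for every $\A^1$-invariant Nisnevich sheaf of sets $\calF$. A connected $X\in\Sm_k$ is \emph{admissible} if there is a separable morphism $Y\to X$ with $Y$ weakly $\A^1$-connected.
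\end{definition}

Taking for $\calF$ a constant sheaf shows that a weakly $\A^1$-connected scheme is connected.

\begin{lemma}\label{lm:admissible}\leavevmode
\begin{enumerate}
\item Every $\A^1$-connected $Y\in\Sm_k$ is weakly $\A^1$-connected.
\item If $X$ is admissible, then $\calO(X)^\times=k^\times$, and $X_{k'}$ is admissible over $k'$ for every field extension $k'/k$.
\end{enumerate}
\end{lemma}

\begin{proof}
An $\A^1$-invariant sheaf of sets $\calF$ is an $\A^1$-local space. Hence every morphism $Y\to\calF$ factors uniquely through $\pi_0^{\A^1}(Y)$, which proves (1).

For (2), let $Y\to X$ be as in the definition. The sheaf $\mathbb G_m$ gives $\calO(Y)^\times=k^\times$, and therefore $\calO(X)^\times=k^\times$. If $\calF'$ is an $\A^1$-invariant sheaf on $\Sm_{k'}$, then $U\mapsto\calF'(U_{k'})$ is one on $\Sm_k$. So $Y_{k'}$ is weakly $\A^1$-connected, and in particular connected. The morphism $Y_{k'}\to X_{k'}$ is dominant and generically smooth, so $X_{k'}$ is connected and admissible.
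\end{proof}

\begin{definition}\label{def:family}
Let $X=\Spec R$ be smooth and connected. A \emph{separable family of lines} on $X$ is an embedding of $k$-algebras $R\subset K[t]$, where $K/k$ is a finitely generated separable field extension, such that
\begin{itemize}
\item[(f1)] the map $\Omega^1_{R/k}\otimes_RK(t)\to\Omega^1_{K(t)/k}$ is injective, and
\item[(f2)] the $K$-derivation $\partial/\partial t$ does not vanish on $R$.
\end{itemize}
\end{definition}

If $k$ is separably closed, then $K/k$ is regular. In this case $K\otimes_kk'$ is a field for every algebraic extension $k'/k$, and base change gives a separable family of lines on $X_{k'}$.

\begin{proposition}\label{prop:family}
Every admissible affine scheme $X=\Spec R$ of dimension $n>0$ carries a separable family of lines.
\end{proposition}

\begin{proof}
For connected $U\in\Sm_k$, a morphism $f\colon U\to X$ fails to be separable exactly when $f^*\Omega^n_{X/k}\to\Omega^n_{U/k}$ is zero. In that case $f\circ g$ fails to be separable for every $g\colon U'\to U$. We therefore obtain a presheaf by setting
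\[
\calF(U)=\{\text{separable morphisms }U\to X\}\sqcup\{*\}
\]
for connected $U$, and taking products over connected components in general. The restriction of $f$ along $g$ is $f\circ g$ if this is separable, and is $*$ otherwise. The element $*$ restricts to $*$.

The presheaf $\calF$ is a Nisnevich sheaf. Indeed, let $\{U_i\to U\}$ be a covering with $U$ and all $U_i$ connected. Separability of a morphism $U\to X$ can be tested on any $U_i$, and all the schemes $U_i\times_UU_j$ are non-empty. Hence compatible sections over the $U_i$ are either all equal to $*$, or are all separable morphisms. In the second case they glue uniquely to a separable morphism on $U$.

We have $\calF(\Spec k)=\{*\}$ because $n>0$. By admissibility, $\calF(Y)\ne\{*\}$ for some weakly $\A^1$-connected $Y$. Thus $\calF$ is not $\A^1$-invariant. The maps $\calF(U)\to\calF(U\times\A^1)$ are split injective, so for some connected $U$ there is a separable morphism $U\times\A^1\to X$ that does not factor through $U$.

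With $K=k(U)$, we get an embedding $R\subset K[t]$ that satisfies (f1) and $R\not\subset K$. In characteristic zero, (f2) follows. In characteristic $p$, let $q$ be the largest power of $p$ with $R\subset K[t^q]$, and take $t^q$ as the new variable. Then (f2) holds. So does (f1), since the original map in (f1) factors through $\Omega^1_{K(t^q)/k}\otimes K(t)$.
\end{proof}

\section{Degrees of functions and forms}\label{sect:degrees}

Throughout this section, $K/k$ is a finitely generated separable extension.

\subsection{Positivity}
We grade $\Omega^*_{K[t]/k}$ by giving $\Omega^*_{K/k}$ degree $0$, and both $t$ and $dt$ degree $1$. The degree of a form is the largest degree of a non-zero homogeneous component. We extend it to $\Omega^*_{K(t)/k}$ by the rule $\deg(g\eta)=\deg g+\deg\eta$ for $g\in K(t)$. Then
\begin{equation}\label{eq:degrules}
\deg(\eta\wedge\eta')\le\deg\eta+\deg\eta',\qquad \deg(dg)\le\deg g .
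\end{equation}

\begin{lemma}\label{lm:positive}
Let $R\subset K[t]$ be a separable family of lines on a smooth affine surface.
\begin{enumerate}
\item Every non-zero $\omega\in\Omega^2_{R/k}$ satisfies $\deg\omega\ge1$.
\item If $g,u\in R$ and $dg=u\eta$ for some non-zero $\eta\in\Omega^1_{R/k}$, then $\deg u\le\deg g$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (f1) and (f2), $\Omega^1_{R/k}$ spans a two-dimensional subspace of $\Omega^1_{K(t)/k}$ on which $\partial/\partial t$ is a non-zero linear form. So the contraction of $\omega$ with $\partial/\partial t$ is non-zero. Thus $\omega$ is a polynomial form involving $dt$, which proves (1). In (2), the image of $\eta$ is a non-zero polynomial form, so $\deg\eta\ge0$. Now apply \eqref{eq:degrules}.
\end{proof}

\subsection{A degree inequality}\label{subsect:inequality}
Assume now that $K/k$ is regular. Let $r,s\in K(t)^\times$, not both of degree zero, satisfy
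\[
\Theta:=\frac{dr}{r}\wedge\frac{ds}{s}\ne0 .
\]
Then $\deg\Theta\le0$ by \eqref{eq:degrules}. Since $k(r,s)/k$ is separable, $r$ and $s$ are algebraically independent over $k$. The Laurent monomials in $r,s$ of degree zero form an infinite cyclic group. Let $w$ be a generator, and let $c\in K^\times$ be its value at $t=\infty$.

For non-zero $g\in k[r^{\pm1},s^{\pm1}]$, let $\deg_0g$ be the largest degree of a monomial occurring in $g$, and let $g^+$ be the sum of the terms of that degree. Thus $g^+$ is a monomial times $\psi(w)$, for a polynomial $\psi$ over $k$. Let $m(g)$ be the multiplicity of $c$ as a root of $\psi$. If $m(g)=0$, then $\deg g=\deg_0g$. If $m(g)>0$, then $c\in k$, because $k$ is algebraically closed in $K$.

In characteristic zero, the next inequality is a form of the one in \cite{SU}, whose proof differentiates repeatedly. We use monomial changes of variables instead.

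\begin{proposition}\label{prop:inequality}
We have $\deg g\ge\deg_0g+m(g)\deg\Theta$.
\end{proposition}

\begin{proof}
We argue by induction on the non-negative integer $-\deg\Theta$. We may assume that $m=m(g)>0$, so that $c\in k^\times$. Choose a monomial $r_1$ of negative degree such that $r_1$ and $w$ form a basis of the group of monomials. Put $s_1=w-c$, so $\deg s_1<0$. The form $\Theta_1$ attached to $(r_1,s_1)$ satisfies $\Theta=\pm(s_1/w)\Theta_1$. Hence
\[
\deg\Theta=\deg s_1+\deg\Theta_1<\deg\Theta_1\le0,
\]
and the induction hypothesis applies to $(r_1,s_1)$.

Write $g=Mg_1$, where $M$ is a monomial in $r,s$ of degree $\deg_0g$, and $g_1\in k[r_1,w]=k[r_1,s_1]$. The polynomial $g_1(0,s_1)$ vanishes to order exactly $m$ at $s_1=0$. In particular, the monomial $s_1^m$ occurs in $g_1$.

Form $\deg_0g_1$, $g_1^+$ and $m(g_1)$ with respect to $(r_1,s_1)$. Then $\deg_0g_1\ge m\deg s_1$. Since $r_1$ and $s_1$ have negative degrees, every monomial $r_1^is_1^j$ of $g_1^+$ has $0\le j\le m$. A generator of the monomials of degree zero involves $s_1$ with a non-zero exponent. So the polynomial $\psi$ for $g_1$ can be taken of degree at most $m$, and $m(g_1)\le m$. By induction,
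\[
\deg g_1\ge m\deg s_1+m\deg\Theta_1=m\deg\Theta .
\]
Adding $\deg M$ proves the claim.
\end{proof}

\section{Purely inseparable descent}\label{sect:descent}

In this section, $k$ is separably closed of characteristic $p>0$, and $k'=k(\theta)$ is a purely inseparable extension of degree $p$. We fix an admissible affine surface $X=\Spec R$ such that $R'=R\otimes_kk'$ is a polynomial ring in two variables over $k'$.

Let $\partial$ be the $R$-linear derivation of $R'$ with $\partial\theta=1$. The algebra $\operatorname{End}_k(k')$ is generated by $k'$ and $\partial$. Therefore every $\partial$-stable $k'$-subspace of $R'$ is spanned by elements of $R$.

By Proposition \ref{prop:family} there is a separable family of lines $R\subset K[t]$. We use its base change $R'\subset(K\otimes_kk')[t]$ to define degrees of functions, and of forms over $k'$. As $\partial$ acts on the coefficients of a polynomial in $t$, we have
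\begin{equation}\label{eq:partial}
\deg\partial g\le\deg g\qquad\text{for all } g\in R'.
\end{equation}
Choose coordinates $R'=k'[x,y]$ for which $\deg x+\deg y$ is minimal, with $\deg x\le\deg y$. Then $\deg y>0$. We use the notation of Section \ref{subsect:inequality} for $(r,s)=(x,y)$ over $k'$.

\subsection{Invariance of the weighted degree}

\begin{proposition}\label{prop:weighted}
We have $\deg_0\partial g\le\deg_0g$ for all $g\in R'$.
\end{proposition}

\begin{proof}
Let $g^\partial$ be obtained from $g\in k'[x,y]$ by applying $\partial$ to the coefficients. Then
\begin{equation}\label{eq:chain}
\partial g=g_x\,\partial x+g_y\,\partial y+g^\partial ,\qquad \deg_0g^\partial\le\deg_0g .
\end{equation}
So it suffices to prove the claim for $g=x$ and $g=y$.

If $c\notin k'$, then $\deg=\deg_0$ and we conclude by \eqref{eq:partial}. This includes the case $\deg x=0$, where we may take $w=x=c$. So assume that $c\in k'$, and write $\deg x=ae$ and $\deg y=be$ with $a\le b$ coprime positive integers. Take $w=y^a/x^b$ and put
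\[
h=y^a-cx^b .
\]
If $a=1$, the coordinates $x,h$ contradict minimality. Thus $2\le a<b$. We rescale by setting $\delta=\deg/e$ and $\delta_0=\deg_0/e$.

Write $g^+=h^m\tilde g$ with $h\nmid\tilde g$, so that $m=m(g)$. Lemma \ref{lm:positive}(1) gives $\deg\Theta>-(a+b)e$. Hence Proposition \ref{prop:inequality} yields
\begin{equation}\label{eq:bound}
\delta(g)>m(ab-a-b)+\delta_0(\tilde g)\qquad\text{if } m\ge1 .
\end{equation}

Call $g$ \emph{small} if $\delta(g)\le b$. The small polynomials form a $\partial$-stable $k'$-subspace containing $x$ and $y$. We claim that each of them is of one of the following types:
\begin{itemize}
\item[(s0)] $\delta_0(g)=\delta(g)$;
\item[(s1)] $a=2$ and $g^+\in k'^\times h$, with $b=3$ if $\delta(g)\le2$;
\item[(s2)] $(a,b)=(2,3)$, $g^+\in k'^\times h^2$, and $\delta(g)>2$.
\end{itemize}
Indeed, suppose $g$ is small and $m\ge1$. If $a\ge3$, then $ab-a-b\ge2b-3>b$, contradicting \eqref{eq:bound}. So $a=2$, $b$ is odd, and $m(b-2)+\delta_0(\tilde g)<\delta(g)\le b$. This forces $\tilde g$ to be constant and leaves only (s1) and (s2). In particular,
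\begin{equation}\label{eq:values}
g\text{ small}\quad\Longrightarrow\quad \delta_0(g)\le b\ \text{ or }\ \delta_0(g)\in\{2b,4b\}.
\end{equation}
It remains to show that $\partial x$ and $\partial y$ are of type (s0). For this we may assume $a=2$.

\smallskip
\emph{Step 1: the polynomial $q=\partial x$ is of type} (s0). Suppose not. Since $\delta(q)\le2$, we have $b=3$ and
\[
q=\kappa y^2+yP(x)+Q(x),
\]
where $\kappa\in k'^\times$, $P$ is at most linear, and $Q$ is cubic. Also $\delta(\partial q)\le2$, so $\delta_0(\partial q)\le6$. By \eqref{eq:chain},
\begin{equation}\label{eq:step1}
\delta_0(q_xq+q_y\,\partial y)\le6 .
\end{equation}

If $p=2$, then $\delta_0(q_xq)=10$ and $q_y=P(x)$. By \eqref{eq:values}, $\delta_0(q_y\partial y)$ is at most $8$ or at least $12$. This contradicts \eqref{eq:step1}.

If $p\ne2$, we replace $y$ by $y+P(x)/2\kappa$. This changes neither $\deg y$ nor $c$ nor $\delta_0$, and it makes $P=0$. By \eqref{eq:values}, the weighted degree of $q_y\partial y=2\kappa y\,\partial y$ is at most $6$ or odd. If $q_x=Q'(x)$ were non-constant, $\delta_0(q_xq)$ would be even and larger than $6$, contradicting \eqref{eq:step1}. Hence $q_x\in k'$, and
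\[
d(q-q_xx)=2\kappa y\,dy .
\]
Lemma \ref{lm:positive}(2) gives $3=\delta(y)\le\delta(q-q_xx)\le2$, a contradiction.

\smallskip
\emph{Step 2: the polynomial $g=\partial y$ is of type} (s0). By Step 1 and \eqref{eq:chain},
\begin{equation}\label{eq:step2}
\delta_0(\partial f-f_yg)\le\delta_0(f)\qquad\text{for all } f\in R'.
\end{equation}
Suppose that $g^+=\kappa h^m$ with $m\in\{1,2\}$. If $g_y$ is non-constant, then \eqref{eq:step2} gives $\delta_0(\partial g)=\delta_0(g_y)+2mb$. This lies in $(2b,3b]$ when $m=1$ and exceeds $4b$ when $m=2$, contradicting \eqref{eq:values}. Hence $g_y\in k'$. In particular, the $y$-derivative $2m\kappa yh^{m-1}$ of $g^+$ vanishes, so $p=2$.

The polynomial $g_1=g-g_yy$ is small and lies in $k'[x,y^2]$, and $dg_1=g_x\,dx$. By Lemma \ref{lm:positive}(2), $g_x$ is small. If $m=1$, the leading form of $g_x$ is a non-zero multiple of $x^{b-1}$. Then $\delta(g_x)=2b-2>b$, a contradiction.

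So $m=2$ and $b=3$. Now $g_x\in k'[x^2,y^2]$ and $\delta_0(g_x)\le10$, which excludes types (s1) and (s2). Thus $\delta_0(g_x)\le3$, and $g_x$ is constant. It follows that $g_1-g_xx$ is a non-constant small element of $k'[x^2,y^2]$. Its square root in $\bar k[x,y]$ is non-constant and has $\delta\le3/2$.

The subspace $\{\delta\le3/2\}$ commutes with extension of scalars from $k'$ to $\bar k$. Hence there is a non-constant $f\in R'$ with $\delta(f)\le3/2$, necessarily of type (s1). Since $\delta(\partial f)\le3/2$, we have $\delta_0(\partial f)\le6$. As $\delta_0(g)=12$, \eqref{eq:step2} forces $f_y=0$. Therefore $df=f_x\,dx$, where the leading form of $f_x$ is a non-zero multiple of $x^2$. Lemma \ref{lm:positive}(2) gives $4=\delta(f_x)\le3/2$, a contradiction.
\end{proof}

\subsection{Descent of coordinates}

\begin{theorem}\label{th:descent}
Under the assumptions of this section, $X\cong\A^2_k$.
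\end{theorem}

\begin{proof}
By Proposition \ref{prop:weighted}, each subspace $F_n=\{g\in R':\deg_0g\le n\}$ is spanned by elements of $R$. It suffices to find $x_1,y_1\in R$ with $R'=k'[x_1,y_1]$.

If $\deg x=\deg y$, then $F_{\deg x}$ is the span of $1,x,y$. It has a basis $1,x_1,y_1$ contained in $R$.

If $0<\deg x<\deg y$, then $F_{\deg x}=k'+k'x$ and $y\in F_{\deg y}\subset k'y+k'[x]$. So $R$ contains elements $x_1=\alpha x+\beta$ and $y_1=\gamma y+P(x)$ with $\alpha,\gamma\in k'^\times$.

Finally, suppose $\deg x=0$. Then $F_0=k'[x]$ and $F_{\deg y}=k'[x]\oplus k'[x]y$. The ring $R_0=R\cap F_0$ satisfies $R_0\otimes_kk'=k'[x]$. Thus $W=\Spec R_0$ is a smooth connected curve and $X\to W$ is smooth, so $W$ is admissible. Choose a separable family of lines on $W$. For its degree function, $x$ has some degree $n>0$, and the elements of $k'[x]$ of degree at most $n$ form the space $k'+k'x$. This space is $\partial$-stable, as in \eqref{eq:partial}. Hence $R_0=k[x_1]$ for some $x_1=\alpha x+\beta$.

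The $k[x_1]$-module $(R\cap F_{\deg y})/R_0$ becomes free of rank one over $k'[x_1]$. It is therefore free of rank one, and we take for $y_1$ a lift of a generator.
\end{proof}

\section{The main results on contractible surfaces}\label{sect:main}

We combine Theorem \ref{th:descent} with the following two classical results.

\begin{theorem}[\cite{Fu1,MS,Ru2}]\label{th:FMSR}
Let $k$ be algebraically closed, of any characteristic. A smooth rational affine surface over $k$ that satisfies \eqref{eq:criterion} is isomorphic to $\A^2_k$.
\end{theorem}

\begin{theorem}[\cite{Ka}]\label{th:Kambayashi}
A $k$-scheme that becomes isomorphic to $\A^2$ over a separable algebraic extension of $k$ is isomorphic to $\A^2_k$.
\end{theorem}

By Lemma \ref{lm:admissible}(1), the next result contains Theorem \ref{th:B}.

\begin{theorem}\label{th:criterion}
Let $X$ be an admissible affine surface over a field $k$ with $\Pic(X_{\bar k})=0$. Then $X\cong\A^2_k$.
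\end{theorem}

\begin{proof}
By Lemma \ref{lm:admissible}(2), the hypotheses persist over every algebraic extension of $k$.

Assume first that $k$ is algebraically closed, and write $X=\Spec R$. Then $R^\times=k^\times$, and $\Omega^2_{R/k}$ has a generator $\omega$. Let $\ovX$ be a smooth projective compactification whose boundary $D$ is a simple normal crossings divisor. Choose a separable family of lines $R\subset K[t]$.

The valuation ring $\{\deg\le0\}$ of $K(t)$ has a center on $\ovX$. Near this center, $\Omega^2_{\ovX}(\log D)$ is generated by a wedge product $\vartheta$ of two forms of the shape $dz$ or $dz/z$, with $z$ regular. By \eqref{eq:degrules} we have $\deg\vartheta\le0$. Write $\omega=\rho\vartheta$ with $\rho\in k(X)$. Then $\deg\rho\ge1$ by Lemma \ref{lm:positive}(1).

A non-zero section of $n(K_{\ovX}+D)$, with $n\ge1$, would restrict on $X$ to $g\omega^{\otimes n}$ for some non-zero $g\in R$. The function $g\rho^n$ would be regular at the center, although its degree is positive. This is impossible, so $\overline\kappa(X)=-\infty$.

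In particular, all plurigenera of $\ovX$ vanish. Hence $H^2(\ovX,\calO)=0$, and the Picard scheme of $\ovX$ is smooth. The group $\Pic(\ovX)$ is generated by the components of $D$, so $H^1(\ovX,\calO)=0$. By the criterion of Castelnuovo and Zariski, $\ovX$ is rational. Theorem \ref{th:FMSR} now gives $X\cong\A^2_k$.

Next assume that $k$ is separably closed. By the first case, $X$ becomes a plane over a finite purely inseparable extension. If this extension is non-trivial, it is a tower of extensions of degree $p$ between separably closed fields. Applying Theorem \ref{th:descent} to each step, starting from the top, gives $X\cong\A^2_k$.

The general case follows from Theorem \ref{th:Kambayashi}.
\end{proof}

The argument for affineness below is the one Fujita \cite{Fu2} used for acyclic complex surfaces.

\begin{lemma}\label{lm:affine}
Let $X\in\Sm_k$ be an $\A^1$-contractible surface. Then $X$ is affine and $\Pic(X_{\bar k})=0$.
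\end{lemma}

\begin{proof}
Base change preserves $\A^1$-contractibility \cite[\S3.2]{MV}, and affineness descends. So we may assume $k=\bar k$. Let $\ell$ be a prime invertible in $k$. The Picard group and \'etale cohomology with coefficients in $\Z/\ell$ are representable in $\mathbf H(k)$. Hence $X$ is connected, $\Pic(X)=0$, and $H^3_{\text{\'et}}(X,\Z/\ell)=0$.

Choose a smooth projective compactification $\ovX$ with boundary divisor $D$. Poincar\'e duality gives $H^1_c(X,\Z/\ell)=0$, so $D$ is connected. Since $\Pic(X)=0$, there is an ample divisor $H=H_1-H_2$, where $H_1$ and $H_2$ are effective, supported on $D$, and without common components. Then $H_1\ne0$, and $H_1$ has positive intersection number with each of its components.

Suppose an effective divisor $A$ supported on $D$ has this last property, and let $D'\not\subset A$ be a component of $D$ that meets $A$. Then $NA+D'$ has the same property for $N\gg0$. As $D$ is connected, we obtain such an $A$ whose support is all of $D$. Every other irreducible curve $C$ meets $D$, because $H\cdot C>0$. So $A$ is ample by the Nakai--Moishezon criterion, and $X$ is affine.
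\end{proof}

\begin{theorem}\label{th:contractible}
For any field $k$, a surface $X\in\Sm_k$ is $\A^1$-contractible if and only if $X\cong\A^2_k$.
\end{theorem}

\begin{proof}
The plane is $\A^1$-contractible. Conversely, an $\A^1$-contractible surface is $\A^1$-connected, and hence admissible. The claim follows from Lemma \ref{lm:affine} and Theorem \ref{th:criterion}.
\end{proof}

\section{Retracts, subalgebras, and fibrations}\label{sect:applications}

We now give the applications. A $k$-subalgebra $A$ of $B$ is a \emph{retract} if there is a homomorphism $B\to A$ that restricts to the identity on $A$.

\begin{theorem}\label{th:retracts}
Let $k$ be any field. Every two-dimensional retract of $k[x_1,\dots,x_n]$ is a polynomial ring over $k$. Every retract of $k[x_1,x_2,x_3]$ is a polynomial ring over $k$.
\end{theorem}

\begin{proof}
A retract $A$ of a polynomial ring is finitely generated and formally smooth, hence smooth. The scheme $\Spec A$ is a retract of $\A^n_k$, so it is $\A^1$-contractible. The first claim follows from Theorem \ref{th:contractible}.

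Retracts of dimension at most one are polynomial rings by \cite{Co}. If $\dim A=n$, the kernel of the retraction is a prime ideal of height zero, so $A$ is the whole ring. This proves the second claim.
\end{proof}

Together with \cite{Gu}, this shows that in positive characteristic Costa's question has a positive answer exactly for $n\le3$. The next result was proved for perfect fields by Russell \cite{Ru2}.

\begin{corollary}
Let $k$ be any field, and let $A\subset k[x_1,\dots,x_n]$ be a smooth two-dimensional $k$-subalgebra such that $A\otimes_k\bar k$ is factorial. If $k(x_1,\dots,x_n)$ is separable over the fraction field of $A$, then $A$ is a polynomial ring over $k$.
\end{corollary}

\begin{proof}
The morphism $\A^n_k\to\Spec A$ is separable, so Theorem \ref{th:criterion} applies.
\end{proof}

\begin{corollary}\label{cor:fibers}
Let $S$ be a noetherian scheme of finite dimension, and let $X\to S$ be smooth, separated, of finite type, and of relative dimension two. If $X\to S$ is an isomorphism in $\mathbf H(S)$, then $X_s\cong\A^2_{k(s)}$ for every $s\in S$.
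\end{corollary}

\begin{proof}
Base change along $\Spec k(s)\to S$ and apply Theorem \ref{th:contractible}.
\end{proof}

\section{A family of non-contractible forms}\label{sect:example}

In this section we show that Theorem \ref{th:B} fails for inseparable morphisms. Let $k$ have characteristic $p>2$, let $\lambda\in k\setminus k^p$, and consider the surface
\[
X_\lambda\colon\quad y^2=x^p+\lambda z^p+z .
\]
Over $k(\lambda^{1/p})$ it is a plane, with coordinates $y$ and $x+\lambda^{1/p}z$.

\begin{proposition}
There is a finite surjective morphism $\A^2_k\to X_\lambda$, but $X_\lambda$ is not admissible. In particular, $X_\lambda$ is not $\A^1$-connected and is not isomorphic to $\A^2_k$.
\end{proposition}

\begin{proof}
In $k[u,v]$, put
\[
z=\lambda^2+\lambda u^p+v^p,\qquad w=\tfrac12(u+z),\qquad y=\lambda+w^p,\qquad x=w^2-v .
\]
Both sides of the equation of $X_\lambda$ then equal $\lambda^2+\lambda u^p+\lambda z^p+w^{2p}$. The ring $k[u,v]=k[x,y,z][w]$ is finite over $k[x,y,z]$, since $w^p=y-\lambda$. This gives the required morphism.

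If $X_\lambda$ were admissible, it would carry a separable family of lines $\calO(X_\lambda)\subset K[t]$. The number $n=\max(\deg x,\deg z)$ would be positive. Since $K/k$ is separable, $\lambda\notin K^p$, so $\deg(x^p+\lambda z^p)=pn$. Therefore $\deg y=pn/2>\deg z$. On the other hand, $dz=2y\,dy$, so Lemma \ref{lm:positive}(2) gives $\deg y\le\deg z$. This is a contradiction.
\end{proof}

\end{document}
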